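\documentclass[a4paper,10pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{setup}[subsection]{}
\theoremstyle{plain}
\newtheorem*{mainthm1}{First main theorem}
\newtheorem*{mainthm2}{Second main theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
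\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\title{The enstrophy cascade for randomly forced fluids on surfaces:
a Lagrangian approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional Euler equations driven by additive noise and
regularised by a vanishing hyperviscosity of high order. For every sufficiently
non-degenerate noise with finite enstrophy input, we prove that the stationary
measures carry a positive enstrophy flux up to the dissipation scale and
transfer energy to larger scales. The result holds on all flat tori and on
generic spheres. It needs no hypothesis on the solutions, no smallness
condition and no stable background flow. The proof uses Cameron--Martin shifts
to insert wave packets along the material level curves of the vorticity.
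\end{abstract}

\textbf{MSC2020:} 35Q31 (primary); 60H15, 76F02, 37L40, 76F25\\[2mm]
\textbf{Keywords:} stochastic Euler equation, enstrophy cascade, anomalous
dissipation, Kuksin measure, action-angle coordinates

\tableofcontents

\section*{Introduction and main result}

An ideal fluid in two dimensions conserves both energy and enstrophy. Building
on an observation of Fj{\o}rtoft \cite{Fj}, Kraichnan \cite{Kr} and Batchelor
\cite{Ba} predicted what happens when such a fluid is stirred at random and
weakly damped. Enstrophy should flow to arbitrarily small scales, at a rate that
does not vanish with the damping, and energy should move the other way. We prove
this for white-in-time forcing and a hyperviscous damping.

The Cauchy problem for the stochastically forced Euler equations is treated in
\cite{BF,BP,GV}. Maurelli, Modin and Schmeding \cite{MMS} solved it locally on
compact manifolds by passing to Lagrangian variables, see also \cite{BMS}. They
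proposed to use this point of view to study stationary measures. Kuksin
\cite{Ku,KS} had shown that, when damping and noise vanish at matching rates, the
stationary measures accumulate at invariant measures of the Euler flow. Latocca
\cite{La} carried out the construction with hyperviscosity. The cascade is then
the statement that part of the enstrophy balance is lost in the limit. Whether
this happens is left open, for ordinary viscosity, in
\cite[Section 5.2]{KS2} and \cite[Section 2.1]{GSV}. We know of no answer in the
literature for any order of dissipation.

The closest results are of three kinds. First, Bedrossian, Coti Zelati,
Punshon-Smith and Weber \cite{BCPW} derive the flux laws from an assumed
dissipation anomaly. They also note that white-in-time forcing and hyperviscosity
are standard in numerical work. (A friction of fixed strength rules the anomaly
out \cite{CR}.) Second, a cascade is known for passive scalars \cite{BCG,BBPS}, and
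anomalous enstrophy dissipation is known under a rough transport noise \cite{GLP}.
In both cases the mixing is done by a prescribed velocity field. Third, shearing
creates small scales in the unforced Euler equations \cite{BM,DEJ,AS}, and the
same mechanism underlies the formal kinetic theory of \cite{BNT}. These works do
not give rigorous control of the forced stationary state, whose large scales are
unknown and may be chaotic.

We now describe the model. Let $K$ be a closed, connected, oriented Riemannian
surface and $H$ the space of $L^2$-functions on $K$ with mean zero. We consider
\begin{equation}\label{eq:main}
 d\omega+(u\cdot\nabla\omega+\nu L\omega)\,dt=\sqrt\nu\,dW,
 \qquad u=U\omega:=\nabla^\perp\Delta^{-1}\omega .
\end{equation}
Here $L=(-\Delta)^m-l_1\Delta+l_0$ with an integer $m\ge1$ and $l_0,l_1\ge0$, so
friction and ordinary viscosity may be present. The process $W$ is a Wiener
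process in $H$ whose covariance $Q$ does not depend on $\nu$. A rescaling of time
and amplitude turns \eqref{eq:main} into the equation with noise $dW$ and damping
$\nu^{2/3}L$. For $\nu=0$, \eqref{eq:main} is the Euler equation if $K$ is a sphere
or a flat torus (with zero momentum). On other surfaces it is the Euler--Arnold
equation of the group of Hamiltonian diffeomorphisms.

Call a function \emph{uniformly distributed} if it pushes the area forward to a
multiple of Lebesgue measure on an interval. We make two assumptions.
\begin{itemize}
\item[(K)] If $K$ is a sphere, no Laplace eigenfunction in $H$ is uniformly
distributed.
\item[(Q)] $\tr Q<\infty$, and $Q\ge c(-\Delta)^{-r}$ for some $c>0$ and
$r\in(1,3/2)$.
\end{itemize}
Every torus satisfies (K), and so does a generic sphere
(Remark \ref{rem:generic}). Condition (Q) holds for any trace-class covariance
plus an arbitrarily small multiple of $(-\Delta)^{-r}$. The added term is a force
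of class $C^{1,s}$ for $s<r-1$.

Let $A=(-\Delta)^{-1}$. The inputs of enstrophy and energy, in units of $\nu$, are
$\eta_Z=\frac12\tr Q$ and $\eta_E=\frac12\tr AQ$. Let $P_k$ be the spectral
projection onto $\sqrt{-\Delta}\le k$, and put $P_k^\perp=1-P_k$ and
$\|f\|_s=\|(-\Delta)^{s/2}f\|_{L^2}$. Shearing and damping act on the same time
scale at the wavenumber
\[
 N:=\nu^{-1/(2m+1)} .
\]

\begin{mainthm1}
For each $r\in(1,3/2)$ there is an $m_0$ with the following property. If $m\ge m_0$
and \textup{(K)}, \textup{(Q)} hold, there are $c_*,\nu_0>0$ such that every
stationary measure $\mu_\nu$ of \eqref{eq:main} with $0<\nu\le\nu_0$ satisfies
\[
 \int\|P^\perp_{c_*N}\,\omega\|_m^2\,d\mu_\nu\ \ge\ c_* .
\]
\end{mainthm1}

So a fixed fraction of the enstrophy is dissipated at wavenumbers where, in the
limit, none is injected. The nonlinearity has to carry it there. Define the mean
fluxes through the wavenumber $k$, counted positive towards small scales, by
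\[
 \Pi^Z_\nu(k)=\frac1\nu\int\lan u\cdot\nabla\omega,P_k\omega\ran\,d\mu_\nu,\qquad
 \Pi^E_\nu(k)=\frac1\nu\int\lan u\cdot\nabla\omega,AP_k\omega\ran\,d\mu_\nu .
\]

\begin{mainthm2}
Under the same assumptions there is a $k_*$ such that
\[
 c_*/2\le\Pi^Z_\nu(k)\le\eta_Z\qquad\text{for }\nu\le\nu_0\text{ and }
 k_*\le k\le c_*N .
\]
Let $\mu_0$ be the weak limit of stationary measures along a sequence $\nu\to0$.
Then the fluxes have limits $\Pi_0^Z(k)$, $\Pi^E_0(k)$ along this sequence, and
there is an $\eta_*\ge c_*$ such that
\begin{align*}
 \int\lan L\omega,\omega\ran\,d\mu_0&=\eta_Z-\eta_*, &
 \lim_{k\to\infty}\Pi_0^Z(k)&=\eta_*,\\
 \int\lan L\omega,A\omega\ran\,d\mu_0&=\eta_E, &
 \int_0^\infty\Pi_0^E(k)\,2k\,dk&=-\eta_* .
\end{align*}
\end{mainthm2}

The enstrophy flux is thus asymptotically constant and positive, and the energy
flux is directed on balance towards large scales. Some non-degeneracy is
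necessary. If the noise and the initial datum lie in one eigenspace of $\Delta$,
the nonlinearity vanishes and there is no flux. Our assumptions are probably far
from necessary, however. The order $m_0$ is large, so the Navier--Stokes case
$m=1$ is not covered, and (Q) excludes smooth noise.

The proof is by contradiction and has three steps. We first weight the stationary
measure by a function of energy and enstrophy. This exhibits an event of positive
probability on which the vorticity has a band of closed level curves that rotate
at different mean speeds. Next we measure the vorticity against a wave packet
carried by these curves. The packet is sheared to the wavenumber $N$, so if nothing
is dissipated there, the measurement must be $o(\sqrt\nu)$. Finally we shift the
noise so that exactly such a packet, of size $\sqrt\nu$, is added to the solution.
The shift also cancels the action of the packet on the rest of the fluid, which is
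why instabilities play no role. Since the velocity of a sheared packet decays,
the shift has bounded Cameron--Martin norm. It therefore cannot turn a likely
event into an unlikely one.

Several ingredients are classical. The decay of the velocity is Orr's mechanism
\cite{Orr}, and our packets are regularised versions of Case's singular modes
\cite{Ca}. The persistence of twisting near steady states is studied in \cite{DEJ}.
Cancelling a nonlinear interaction by a shift of the noise is the idea behind
asymptotic couplings, see \cite{BKS}. Balance relations for functions of conserved
quantities appear in \cite[Chapter 5]{KS}, and our weight is suggested by the
minimum enstrophy principle \cite{BH}.

Section \ref{sec:tilt} selects the event. Section \ref{sec:geo} constructs
coordinates that follow the level curves up to time $N$. Section \ref{sec:waves}
contains the second step, and Section \ref{sec:cascade} contains the third step and
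the proofs of the main theorems. Section \ref{sec:ext} discusses what remains
open. Appendix \ref{app} collects the facts on level curves that we use.

\paragraph*{Notation and Conventions}
We write $\|\cdot\|$ for the $L^2$-norm and $\lan f,g\ran=\int_Kfg$, without complex
conjugation. The norms $\|\cdot\|_s$ are extended in the usual way to functions with
non-zero mean. Constants $C,c>0$ may depend on $K$, $Q$, $L$, on the choices made in
\ref{setup:contra} and on the number of derivatives taken. They never depend on
$N$, on time, on the sample or on the parameters of a packet. The symbols $o(\cdot)$
and $O(N^{-\infty})$ are uniform in the same sense, and $N$ is always large.

The letter $p$ denotes an \emph{absolute} constant, in particular one independent of
$m$. It takes finitely many values in the course of the proof. We put
\[
 \rho=3/2-r,\qquad\gamma=\rho/1000 .
\]
We then fix $\delta>0$ with $p\delta\le\gamma/10$ for all these values, and finally
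$m_0$ so large that $\delta m_0$ exceeds $1000$ and all the values of $p$. A function
or tensor $f$ is \emph{tame} if $\|f\|_{C^j}\le C_jN^{p\delta(j+1)}$ for all $j\ge0$.

\section{Stationary measures and steady flows}\label{sec:tilt}

In this section we show that a stationary solution spends most of a long time
interval near Laplace eigenfunctions with positive probability. Up to
Corollary \ref{cor:support} we only need that $m\ge1$ and that $Q$ is injective and
of trace class.

\begin{setup}\label{setup:standard}
For $\omega_0\in H$ and almost every path of $W$, equation \eqref{eq:main} has a
unique solution in $C([0,T];H)\cap L^2(0,T;H^m)$, which is measurable in
$(\omega_0,W)$. Stationary measures exist, and each of them satisfies
\begin{equation}\label{eq:balance}
 \int\lan L\omega,\omega\ran\,d\mu_\nu=\eta_Z,\qquad
 \int\lan L\omega,A\omega\ran\,d\mu_\nu=\eta_E,\qquad
 \int e^{c\|\omega\|^2}d\mu_\nu\le C .
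\end{equation}
See \cite[Chapter 2]{KS} for $m=1$. The same energy estimates apply to every $m$ and
$K$.

Write $Z=\frac12\|\omega\|^2$ and $E=\frac12\lan A\omega,\omega\ran$, and define
\[
 \lambda(\omega)=\frac{2\eta_Z}{\eta_E}\,e^{-E},\qquad G=Z+\lambda .
\]
The gradient of $G$ in $H$ is $G'=\omega-\lambda A\omega$. Its non-trivial zeros are
Laplace eigenfunctions. For $\beta>0$ let $\mu^\beta$ be the probability measure
proportional to $e^{-\beta G}\mu$.
\end{setup}

\begin{lem}\label{lem:tilt}
Uniformly in $\nu$ and $\beta$ we have $\mu_\nu^\beta\le e^{C\beta}\mu_\nu$ and
\begin{equation}\label{eq:tilt}
 \int\big(\|\omega\|_m^2+\beta\|Q^{1/2}G'\|^2\big)\,d\mu^\beta_\nu\le C,\qquad
 \int\min(E,1)\,d\mu_\nu^\beta\ge c .
\end{equation}
\end{lem}

\begin{proof}
The first claim follows from $G\ge0$ and Jensen's inequality. The nonlinearity
conserves $G$. So It\^o's formula for $e^{-\beta G}$ and stationarity give
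\[
 \int\Big(\lan G',L\omega\ran+\frac\beta2\|Q^{1/2}G'\|^2\Big)d\mu_\nu^\beta
 =\int\Big(\eta_Z-\lambda\eta_E+\frac\lambda2\|Q^{1/2}A\omega\|^2\Big)d\mu_\nu^\beta .
\]
Separating the eigenvalues below $4\eta_Z/\eta_E$, we find
$\lan G',L\omega\ran\ge\frac12\|\omega\|_m^2-C\lambda E$. Moreover
$\|Q^{1/2}A\omega\|^2\le CE$, $\lambda E\le C\min(E,1)$ and
$\eta_Z-\lambda\eta_E\le-\eta_Z+2\eta_Z\min(E,1)$. Hence
\[
 \eta_Z+\frac12\int\big(\|\omega\|_m^2+\beta\|Q^{1/2}G'\|^2\big)\,d\mu^\beta_\nu
 \le C\int\min(E,1)\,d\mu_\nu^\beta ,
\]
which contains both estimates.
\end{proof}

The following consequence is not needed later, but it also holds for the
Navier--Stokes equations.

\begin{cor}\label{cor:support}
The support in $H$ of every inviscid limit $\mu_0$ of stationary measures contains a
non-zero Laplace eigenfunction.
\end{cor}

\begin{proof}
By Fatou's lemma, \eqref{eq:tilt} holds for $\mu_0^\beta$. Any limit point as
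$\beta\to\infty$ is carried by $\operatorname{supp}\mu_0\cap\{G'=0\}$ and is not the
Dirac mass at $0$.
\end{proof}

\begin{setup}\label{setup:contra}
From here to the proof of the first main theorem, we suppose that it fails. Then
there are stationary measures along a sequence $\nu\to0$, and numbers
$\bar c=\bar c(\nu)\to0$, with
$\int\|P^\perp_{\bar cN}\omega\|_m^2\,d\mu_\nu\to0$. Increasing $\bar c$, we may assume
$\bar c\ge1/\log N$. Let $\beta=\beta(\nu)\to\infty$ so slowly that, with the constant
of Lemma \ref{lem:tilt},
\begin{equation}\label{eq:slow}
 \beta e^{C\beta}\Big(\sqrt{\nu N}+\int\|P^\perp_{\bar cN}\omega\|_m^2\,d\mu_\nu\Big)\to0 .
\end{equation}
By \eqref{eq:tilt}, a subsequence of $\mu_\nu^\beta$ converges weakly on $H^{m-1}$. The
limit is carried by $\{G'=0\}$, and its support contains an eigenfunction
$\omega_*\ne0$.

We now use the terminology of \ref{setup:band}. By Lemma \ref{lem:twist}, $\omega_*$ has
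a band whose signed frequency $a$ satisfies $a'>0$. We write its interval as $I_5$,
where
\[
 I_j=[w_c-jd,\,w_c+jd].
\]
After decreasing $d$, there is an open ball $\cU\subseteq H^{m-1}$ centred at $\omega_*$
in which every function has a nearby band over $I_5$. On these bands the gradient,
the period and $a'$ are bounded above and below by positive constants. We have
$\mu_\nu^\beta(\cU)\ge c$. Let $\PP$ be the law of $(\omega,W)$ when $\omega_0$ has the
distribution $\mu_\nu^\beta(\,\cdot\,|\,\cU)$.

For a constant $C_0$ put
\[
 b(t)=1+\|\omega_t\|_m,\qquad
 \tau=N\wedge\inf\Big\{t:\|\omega_t\|\ge C_0\text{ or }\|W_t\|\ge N\text{ or }
 \int_0^tb^2\ge C_0N\Big\}.
\]
\end{setup}

\begin{lem}\label{lem:good}
Let $\lambda_0=\lambda(\omega_0)$. There are $C_0$ and a deterministic $o(N)$ such that the
event $\cG$ defined by
\[
 \tau=N,\qquad\sum_{0\le j\le N}b(j)^2\le C_0N,\qquad
 \int_0^N\big(\|P^\perp_{\bar cN}\omega\|_m^2+\|\omega-\lambda_0A\omega\|^2\big)dt\le o(N)
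\]
has probability $\PP(\cG)\ge0.99$.
\end{lem}

\begin{proof}
Let $\Gamma=\sup_{t\le N}(|Z(\omega_t)-Z(\omega_0)|+|E(\omega_t)-E(\omega_0)|)$. By It\^o's formula
and \eqref{eq:balance}, its mean under the stationary law is at most $C\sqrt{\nu N}$. So
$\PP(\Gamma\le1/\beta)\to1$ by \eqref{eq:slow}. On this event $\|\omega_t\|\le C$,
$|\lambda(\omega_t)-\lambda_0|\le C/\beta$ and $e^{-\beta G(\omega_0)}\le Ce^{-\beta G(\omega_t)}$.
Stationarity of $\mu_\nu$ therefore gives
\[
 \EE\big[\mathbf 1_{\Gamma\le1/\beta}\,F(\omega_t)\big]\le C\int F\,d\mu_\nu^\beta
 \qquad(F\ge0,\ t\le N).
\]
As $Q$ is injective, compactness yields
$\|f\|^2\le\eps\|f\|_m^2+C_\eps\|Q^{1/2}f\|^2$ for every $\eps>0$. Thus
$\int\|G'\|^2d\mu_\nu^\beta\to0$. The lemma follows from \eqref{eq:tilt}, \eqref{eq:slow} and
the inequalities of Markov and Doob.
\end{proof}

\section{Action-angle coordinates along the flow}\label{sec:geo}

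The eigenfunction $\omega_*$ may be unstable, and the solution may leave $\cU$. We show
that the band survives nevertheless, with bounds that are polynomial in the
instantaneous norm of the vorticity. Throughout, $t\le\tau$.

\begin{setup}
With $P=P_{N^\delta}$, define
\[
 q=P(\omega-\sqrt\nu\,W),\quad z=\omega-q,\quad V=Uq,\quad
 R=\partial_tq+V\cdot\nabla q,\quad B=1+\|q\|_{C^{10}} .
\]
The path $q$ is $C^1$, because $\partial_tq=-P(u\cdot\nabla\omega+\nu L\omega)$, and $q_0\in\cU$.
The functions $q$, $\partial_tq$ and $R$ are tame. Put $\eps_0=N^{-\delta m/4}\le N^{-250}$.
\end{setup}

\begin{lem}\label{lem:q}
The function $R/(\eps_0b^{1/2})$ is tame, and
\begin{gather}
 \|q\|_m\le\min(b,N^2),\qquad B\le C\min(b,N^2)^{12/m},\qquad
 \|z\|_3\le C\eps_0b^{1/2},\label{eq:q1}\\
 \|\nabla q\|_{L^{2m}}^m\le Cb,\qquad\|\nabla q\|_\infty^m\le CN^{\gamma/2}b .\label{eq:q2}
\end{gather}
In particular $B^p\le C\min(b^{1/2},N^\delta)$ and $\int_0^\tau B^p\,dt\le CN$.
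\end{lem}

\begin{proof}
The bound $\|q\|_m\le b$ is clear. Since $H^{m-1}$ is an algebra,
$\|\partial_tq\|_m\le CN^\delta b^2$. Together with $\|q_0\|_m\le CN^\delta$ this gives
$\|q\|_m\le N^2$. We also have $\|q\|\le C$, $\|z\|\le C\min(1,N^{-\delta m}b)$ and
$\|z\|_m\le2b$. So \eqref{eq:q1} follows by interpolation. Next,
\[
 R=P^\perp(V\cdot\nabla q)+P\Div(Vq-u\omega)-\nu LP\omega .
\]
The $H^2$-norms of these terms are at most $CN^{4-\delta(m-3)}$, $CN^{5\delta}\|z\|$ and
$C\nu N^{\delta(2m+2)}$. Hence $\|R\|_\infty\le\eps_0^2b$, and the first claim follows from
$\|R\|_{C^j}^2\le C\|R\|_\infty\|R\|_{C^{2j}}$.

Let $\Phi_t$ be the flow of $V$. We obtain
\begin{equation}\label{eq:transport}
 \|q_t\circ\Phi_t-q_0\|_\infty\le\int_0^\tau\|R\|_{C^2}\,dt\le N^{-100},
\end{equation}
so $\|q\|_\infty\le C$. The Gagliardo--Nirenberg inequalities now give
$\|\nabla q\|_{L^{2m}}\le C\|q\|_m^{1/m}$ and $\|\nabla q\|_\infty\le C\|q\|_m^{1/(m-1)}$.
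These imply \eqref{eq:q2}.
\end{proof}

\begin{prop}\label{prop:band}
The band of $q_0$ continues to a band $\cA_t$ of $q_t$ over $I_2$ for all $t\le\tau$. On it
$|\nabla q|\ge cB^{-4}$, and its frequency satisfies $\|a_t-a_0\|_{C^1}\le N^{-1}$.
\end{prop}

\begin{proof}
Let $\cB$ be the band of $q_0$ over $I_5$ and
$\cB_t=\{x\in\cB:|q_0(x)-w_c|\le4d-t/N^2\}$. The periods in $\cB$ are bounded and $\Phi_t$
preserves area. So \eqref{eq:transport} gives, for every interval $J$,
\begin{equation}\label{eq:area}
 \operatorname{area}\{x\in\Phi_t(\cB):q_t(x)\in J\}\le C(|J|+N^{-100}).
\end{equation}
Along trajectories, $|\frac d{dt}|\nabla q||\le CB|\nabla q|+|\nabla R|$, and $B\le N$.

We claim that $|\nabla q_t|>N^{-10}$ on $\Phi_t(\cB_t)$. Otherwise equality holds at a first
time $t$, at some point $x_0$. By the differential inequality, $t>1/N$. Apply
Lemma \ref{lem:grad} at $x_0$. On the disc $O$ of that lemma $q_t$ varies by at most
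$CN^{-9}$. Since $O$ is connected, $\Phi_t^{-1}(O)\subseteq\cB_{t-1/N}$. If $O$ contained a
critical point, its trajectory would have $|\nabla q|\le CN^{-100}$ at time $t-1/N$,
contrary to the choice of $t$. So the second alternative of the lemma holds, and
\eqref{eq:area} gives $N^{-25/2}\le CN^{-14}$. This is false, which proves the claim.

Now let $x_0=\Phi_t(x)$ with $x\in\cB$ and $q_0(x)\in I_3$, and put $\eps=|\nabla q_t(x_0)|$. If
$B\eps$ is small, the disc $O$ lies in $\Phi_t(\cB_t)$ and contains no critical point.
Lemma \ref{lem:grad} and \eqref{eq:area} give $\eps^{5/4}\le CB\eps^{3/2}$. In all cases,
therefore, $\eps\ge cB^{-4}$. By the implicit function theorem, the sets
$\cA_t=\Phi_t(\cB)\cap q_t^{-1}(I_2)$ form a continuous family of bands. Finally,
\eqref{eq:adot} and \eqref{eq:transport} bound $a_t-a_0$, first in $C^0$ and then, by
Lemma \ref{lem:chart}, in $C^1$.
\end{proof}

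\begin{setup}\label{setup:coords}
We use the coordinates $(w,\alpha)=(q,\alpha)$ on $\cA_t$ provided by Lemma \ref{lem:moving}.
They are adapted to the filtration, and
\begin{equation}\label{eq:material}
 \partial_t+V\cdot\nabla=\cD+R\partial_w+S\partial_\alpha,\qquad
 \cD=\partial_t|_{w,\alpha}+\Omega(t,w)\partial_\alpha .
\end{equation}
By Lemma \ref{lem:chart}, the chart, its inverse, $a$, $1/a$, $\Omega$ and
$S/(\eps_0b^{1/2})$ are tame. The first five also have $C^4$-norms at most $CB^p$.

With $X=\nabla^\perp q$ we have $V=\lambda_0^{-1}(-X+\nabla^\perp(q-\lambda_0Aq))$. The twist
$\partial_w\Omega=\cT[q,V]$ is linear in $V$, and $\cT[q,X]=a'$. So there is a constant $s_0>0$
with
\begin{equation}\label{eq:twist}
 -\partial_w\Omega\ge s_0-\eps(t),\qquad\text{where }\int_0^N\eps(t)\,dt=o(N)\text{ on }\cG .
\end{equation}
Indeed, we may take $\eps(t)=CB^p\|q-\lambda_0Aq\|_{C^2}\le Cb\,\|q-\lambda_0Aq\|^{1/2}$.
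\end{setup}

\section{Wave packets}\label{sec:waves}

We now test the vorticity against packets carried by the level curves. The bandwidth
$D$ of a packet, and the wavenumber $M$ at which we measure it, are given by
\[
 D=N^{1-\gamma},\qquad M^m=N^{m-1/2+\rho/4} .
\]
Thus $N^{1-1/m}\le M=o(N)$, and $\sqrt\nu=N^{-m-1/2}$.

\begin{defn}\label{def:packet}
Let $(y,\xi)$ be uniformly distributed on $I_{1/4}\times[s_0N/4,s_0N/2]$ and independent of
$(\omega_0,W)$. We include it in $\PP$ and in the initial $\sigma$-algebra, and write $\av$ for
the average over $(y,\xi)$. Fix a real $\varphi\in C_c^\infty(-1,1)$ with $\int\varphi^2=1$, and set
\begin{gather*}
 \phi(t,w)=\int_0^t\Omega(s,w)\,ds,\qquad\Theta=\alpha-\phi(t,w)-\xi w,\\
 F_0=D^{1/2}\varphi(D(w-y)),\qquad\zeta=F_0e^{i\Theta}=f(t,w)e^{i\alpha},\qquad
 \kappa(t)=-\partial_w\phi(t,y)-\xi .
\end{gather*}
Then $\cD\Theta=0$ and $\cD\zeta=0$. Since $|\partial_w\phi|+|\partial_w^2\phi|\le CN$ and $\phi/N$ is tame,
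\begin{equation}\label{eq:profile}
 f(t,w)=D^{1/2}\psi(D(w-y))\,e^{i\kappa(t)w},
\end{equation}
where $\psi$ is independent of $\xi$ and ranges over a bounded subset of $C_c^\infty(-1,1)$.

Let $t_1$ be the first integer time $t\le\tau$ with $\kappa(t)\ge M$, or $\infty$ if there is none.
We have $\kappa\le2M$ up to time $t_1\wedge\tau$. On $\cG$, \eqref{eq:twist} gives
$\kappa\ge s_0N/8$ for $t\ge3N/4$, so $t_1\le3N/4+1$. Let $\cG^*\subseteq\cG$ be the event that in
addition
\[
 \kappa\ge M/2\text{ on }[t_1,N],\qquad|\kappa(j)-M|\ge N^{-2}\text{ for all integers }0\le j\le N .
\]
\end{defn}

If the first condition fails, the function $\kappa+\xi$, which does not depend on $\xi$, takes
the value $\xi+3M/4$ at a time when $\dot\kappa\le0$. By \eqref{eq:twist}, such values form a
set of measure $o(N)$. The second condition excludes a set of $\xi$ of measure $O(1/N)$.
Hence $\PP(\cG\setminus\cG^*)\to0$.

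\subsection*{Estimates for oscillating functions}
\addcontentsline{toc}{subsection}{Estimates for oscillating functions}

There are about $N$ almost orthogonal packets. So averaging over $(y,\xi)$ gains a factor
$N^{-1/2}$.

\begin{lem}\label{lem:bessel}
Let $t\le\tau$ and the function $g$ be independent of $(y,\xi)$. Then
\begin{enumerate}[\upshape(a)]
\item $\av|\lan g,\zeta\ran|^2\le CN^{-1}\|g\|^2$;
\item $\av|\lan g,L\zeta\ran|\le CN^{m-1/2}\,b\,\|g\|_m$;
\item $\av|\lan g,\zeta\ran|\le C_nN^{-n-1/2}\|g\|_n$ for every integer $n\ge0$, provided that
$g=P_D^\perp g$, $B(t)\le C$ and $\kappa(t)\ge s_0N/8$ for all $(y,\xi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ be independent of $\xi$ and supported in the layer $|w-y|\le1/D$. Suppose that
$\int|F|^2d\alpha\le D\,\Gamma(y)$ for each $w$. Plancherel's theorem in $\xi$ and the
Cauchy--Schwarz inequality in $\alpha$ give
\begin{equation}\label{eq:planch}
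 \int_\R|\lan g,Fe^{-i\xi w}\ran|^2d\xi\le C\,\Gamma(y)\,D\int_{|w-y|\le1/D}|g|^2 .
\end{equation}
Taking $\Gamma=C$ and integrating in $y$ proves (a).

For (b), integrate by parts so that at most $m$ derivatives fall on each factor. For $j\le m$
we have $\nabla^j\zeta=\sum_{l\le j}(\xi/N)^lF_le^{-i\xi w}$, where $F_l$ is independent of $\xi$ and
\[
 |F_l|\le CD^{1/2}N^m(1+|\nabla q|)^m .
\]
This holds because the first derivatives of $\alpha-\phi(t,q)$ and $Nq$ are at most
$CN(1+|\nabla q|)$, while those of order $n\ge2$ are at most $CN^n$ by tameness. Across the
layer, $|\nabla q|$ changes by at most $CB^p/D\le1$. So \eqref{eq:planch} applies to the
derivatives of $g$, with $\Gamma(y)=CN^{2m}\int(1+|\nabla q|)^{2m}(y,\alpha)\,d\alpha$. By
\eqref{eq:q2}, $\int\Gamma\,dy\le CN^{2m}b^2$. The Cauchy--Schwarz inequality in $y$ gives (b).

For (c), put $g_1(w)=|a|^{-1}\int ge^{i\alpha}d\alpha$. By \eqref{eq:profile}, $\lan g,\zeta\ran$ is a
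Fourier transform evaluated at $\kappa$. Plancherel's theorem yields
\[
 \av|\lan g,\zeta\ran|^2\le CN^{-2n-1}\sum_{j\le n}D^{2(n-j)}\|\partial_w^jg_1\|^2_{L^2(I_1)} .
\]
The first derivatives of the inverse chart are bounded, since $B\le C$. Those of order $l\ge2$
are at most $CD^{l-1}$. Hence
$\|\partial^j_wg_1\|\le C\sum_{i\le j}D^{j-i}\|g\|_i\le CD^{j-n}\|g\|_n$.
\end{proof}

\begin{setup}
Let $\cS(\mu)$ be the class of functions $F(w,\alpha)$ supported in $|w-y|\le1/D$ with
\[
 |\partial_w^i\partial_\alpha^jF|\le C_{ij}\,\mu\,D^{1/2+i}N^{\gamma j}\qquad(i,j\ge0).
\]
Then $\|F\|\le C\mu$ and $F_0\in\cS(1)$. Multiplication by a tame function maps $\cS(\mu)$ to
$\cS(\mu N^{p\delta})$.
\end{setup}

\begin{lem}\label{lem:wkb}
Let $t\le\tau$, $\kappa(t)\ge M/2$ and $F\in\cS(\mu)$. Then
\begin{enumerate}[\upshape(a)]
\item $\|Fe^{i\Theta}\|_m\le C\mu N^{m+\gamma}b$;
\item $\|Fe^{i\Theta}\|_{-j}\le C_j\,\mu\,(B^4/M)^j$ for all $j\ge0$. In particular
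\[
 \|P_D(Fe^{i\Theta})\|=\mu\,O(N^{-\infty}),\qquad\|Fe^{i\Theta}\|_{1-m}\le C\mu N^{98-m};
\]
\item there is a linear differential operator $\cK\colon\cS(\mu)\to\cS(\mu N^{-2+2\gamma})$ with
\[
 \|\Delta((\cK F)e^{i\Theta})-X(Fe^{i\Theta})\|\le C\mu N^{-2m}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the chain rule, as in the previous proof, and \eqref{eq:q2}.

On the layer we have $\nabla\Theta=\nabla\alpha+(\kappa+O(N/D))\nabla q$. So
$\Lambda=|\nabla\Theta|\ge cMB^{-4}$, and $N^{-1}\nabla\Theta$ and $N/\Lambda$ are tame. For $j\ge0$ we can
write
\[
 \Delta\big(\Lambda^{-2j-2}Fe^{i\Theta}\big)=-\Lambda^{-2j}(F-\mathcal E_jF)\,e^{i\Theta}.
\]
The operator $\mathcal E_j$ is a sum of terms $N^{-1}$, $N^{-1}\partial$ and $N^{-2}\partial^2$ with tame
coefficients, and $j$ enters only through constant factors. As $D/N=N^{-\gamma}$, it maps
$\cS(\mu)$ to $\cS(\mu N^{-\gamma/2})$. Truncate the Neumann series of $1-\mathcal E_j$. For every
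$n$ this gives $F^\sharp\in\cS(\mu)$ with
\[
 \Lambda^{-2j}Fe^{i\Theta}=\Delta\big(\Lambda^{-2j-2}F^\sharp e^{i\Theta}\big)+O_{L^2}(\mu N^{-n}).
\]
Iterating proves (b) for even $j$, and interpolation gives the other values. The two special
cases follow from $B^{4m}\le CN^{96}$. For (c), apply the last formula with $j=0$ to
$X(Fe^{i\Theta})=a(\partial_\alpha F+iF)e^{i\Theta}$.
\end{proof}

\subsection*{Without dissipation there are no outgoing waves}
\addcontentsline{toc}{subsection}{Without dissipation there are no outgoing waves}

\begin{prop}\label{prop:nowave}
In the situation of \ref{setup:contra},
$\ \nu^{-1/2}\,\mathbf 1_{\cG^*}\lan\omega_{t_1},\zeta_{t_1}\ran\to0$ in probability.
\end{prop}

\begin{proof}
We follow the packet from the time $t_1$ until its wavenumber is of order $N$. Everything
below is stopped at $\tau$, or earlier if $\kappa$ drops below $M/2$.

\emph{Step 1: a corrected packet.} Let $\ell=N^{1-3\gamma}$. Define stopping times by $r_0=t_1$ and
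\[
 r_{j+1}=\inf\{t\ge r_j+\ell:\ b(t)\le N^{2\gamma}\}.
\]
The set $\{t\le\tau:b>N^{2\gamma}\}$ has measure less than $\ell$. So the intervals
$[r_j,r_{j+1})$, cut off at $\tau$, have length at most $2\ell$, and there are at most
$N^{3\gamma}+1$ of them. On each interval solve
\[
 \cD F_{n+1}=\cK F_n,\qquad F_{n+1}(r_j)=0\qquad(0\le n<2m).
\]
This amounts to integration along the shifts $\alpha\mapsto\alpha-\phi(t,w)+\phi(s,w)$ with
$|t-s|\le2\ell$. For $i\ge1$ the $i$th $w$-derivative of such a shift is at most
$C_iN^{-\gamma}D^i$, so the shifts preserve $\cS(\mu)$. By induction,
$F_n\in\cS(N^{-n(1+\gamma)})$. Put $F=\sum_{n\le2m}F_n$ and $\tilde\zeta=Fe^{i\Theta}$. This process is
adapted, and
\[
 F-F_0\in\cS(N^{-1-\gamma}),\qquad\|\cD F-\cK F\|\le CN^{-2m}.
\]

\emph{Step 2: the nonlinear terms cancel.} On each interval,
\begin{align*}
 d\lan\omega,\tilde\zeta\ran={}&\big[\lan\omega,(\partial_t+V\cdot\nabla)\tilde\zeta\ran
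 -\lan Uz\cdot\nabla q,\tilde\zeta\ran-\lan Uz\cdot\nabla z,\tilde\zeta\ran\big]dt\\
 &-\nu\lan\omega,L\tilde\zeta\ran\,dt+\sqrt\nu\,\lan\tilde\zeta,dW\ran .
\end{align*}
We have $Uz\cdot\nabla q=XAz$. By Lemma \ref{lem:wkb}(c) and (b),
\[
 -\lan Uz\cdot\nabla q,\tilde\zeta\ran=\lan Az,X\tilde\zeta\ran
 =-\lan\omega,(\cK F)e^{i\Theta}\ran+O(N^{-2m}).
\]
Up to $O(N^{-2m})$, this cancels the term $\lan\omega,(\cD F)e^{i\Theta}\ran$ coming from
\eqref{eq:material}. The function $(R\partial_w+S\partial_\alpha)\tilde\zeta$ has an amplitude in
$\cS(\eps_0b^{1/2}N^2)$. Also $\|Uz\cdot\nabla z\|_{m-1}\le C\|z\|_3\|z\|_m\le C\eps_0b^{3/2}$. By
Lemma \ref{lem:wkb}(b), the square bracket is at most $C\eps_0b^2N^{100-m}+CN^{-2m}$. Its time
integral is $o(\sqrt\nu)$.

\emph{Step 3: the correction is negligible.} By Lemma \ref{lem:wkb}(a),
\[
 \nu\int|\lan\omega,L(\tilde\zeta-\zeta)\ran|\,dt\le C\nu N^{m-1}\int b^2\,dt\le CN^{-m-1}.
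\]
At any time with $b\le N^{2\gamma}$, Lemma \ref{lem:wkb}(b) and \eqref{eq:q1} give
\[
 |\lan\omega,\tilde\zeta-\zeta\ran|\le Cb\,N^{-1-\gamma}B^{4m}M^{-m}\le CN^{-1+97\gamma}M^{-m}.
\]
So the jumps of $\lan\omega,\tilde\zeta\ran$ at the times $r_j$ add up to at most
$CN^{-1+100\gamma}M^{-m}=C\sqrt\nu\,N^{100\gamma-\rho/4}=o(\sqrt\nu)$.

\emph{Step 4: conclusion.} Write $\omega^+=P^\perp_{\bar cN}\omega$, $\omega^-=P_{\bar cN}\omega$ and
$b_+=\|\omega^+\|_m+\bar c\,b$. On $\cG$ we have $\int_0^Nb_+^2=o(N)$. So there is a time
$t_2\in[7N/8,N]$, independent of $(y,\xi)$, with $b(t_2)\le C$ and $b_+(t_2)=o(1)$. By Steps 2
and 3, on $\cG^*$,
\[
 \lan\omega_{t_1},\zeta_{t_1}\ran=\lan P_D^\perp\omega_{t_2},\zeta_{t_2}\ran
 +\nu\int_{t_1}^{t_2}\lan\omega,L\zeta\ran\,dt-\sqrt\nu\,\mathcal M_{t_2}+o(\sqrt\nu),
 \quad\mathcal M_t=\int_{t_1}^t\lan\tilde\zeta,dW\ran .
\]
For the first term, use Lemma \ref{lem:bessel}(c) with $n=m$ for $\omega^+$ and with $n=m+1$ for
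$P_D^\perp\omega^-$. The average of its modulus is at most $C\sqrt\nu\,b_+(t_2)=o(\sqrt\nu)$.

For the second term, apply Lemma \ref{lem:bessel}(b) to $\omega^+$ and (a) to $L\omega^-$. This gives
\[
 \nu\int_0^N\av|\lan\omega,L\zeta\ran|\,dt\le C\nu N^{m-1/2}\int_0^Nb\,b_+\,dt=o(\sqrt\nu).
\]

For the third term, write $Q=\sum_jg_j\otimes g_j$. Lemma \ref{lem:bessel}(a) gives
\[
 \av\|Q^{1/2}P_D^\perp\zeta\|^2\le CN^{-1}\sum_j\|P_D^\perp g_j\|^2=o(N^{-1}),
\]
and $\|\tilde\zeta-P_D^\perp\zeta\|\le C/N$. So the quadratic variation of $\mathcal M$ tends to zero in
mean, and $\sup_t|\mathcal M_t|\to0$ in probability.
\end{proof}

\section{The cascade}\label{sec:cascade}

It remains to show that the noise does produce the waves which
Proposition \ref{prop:nowave} excludes.

\subsection*{Inserting a packet by a shift of the noise}
\addcontentsline{toc}{subsection}{Inserting a packet by a shift of the noise}

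\begin{prop}\label{prop:shift}
Let $0<\sigma\le1$. There are adapted processes $\theta$ (complex valued) and $h$ (with values in
$H$) on $[0,t_1\wedge\tau]$ such that
\begin{enumerate}[\upshape(a)]
\item $\theta_0=0$, and $\omega+\sigma\sqrt\nu\re\theta$ solves \eqref{eq:main} with $W$ replaced by
$W+\sigma\int_0^\cdot h\,dt$;
\item $\|\theta_t\|\le C$, and $\|\theta_{t_1}-\zeta_{t_1}\|=o(1)$ if $t_1\le\tau$;
\item $\EE\int_0^{t_1\wedge\tau}\|h\|_r^2\,dt\le C$, uniformly in $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
The wavenumber $\kappa$ of the packet starts negative and ends near $M$. We keep only the part
of the packet that has already crossed zero.

\emph{Step 1: the inviscid wave.} Let $\mathsf P_+$ be the projection onto positive frequencies
in $w\in\R$. Let $\chi$ be a cut-off supported in $I_1$ and equal to $1$ on $I_{1/2}$. Set
\[
 \theta^0=\chi(w)\,e^{i\alpha}\,(\mathsf P_+f)(t,w).
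\]
By \eqref{eq:profile}, the Fourier transform of $f$ decays rapidly outside a distance $D$ from
$\kappa$. Hence $\|\theta^0_0\|$ and $\|\theta^0_{t_1}-\zeta_{t_1}\|$ are $O(N^{-\infty})$. Since
$\kappa\le2M$, we also have $\|\mathsf P_+f\|_{H^j(\R)}\le C_jM^j$. The chain rule, tameness and
\eqref{eq:q2} give
\begin{equation}\label{eq:theta0}
 \|\theta^0\|_3\le CN^4,\qquad
 \|L\theta^0\|\le CM^{2m}(1+\|\nabla q\|_\infty)^{2m}\le CM^{2m}N^\gamma b^2 .
\end{equation}
Since $\partial_tf=-i\Omega f$, the force needed to create $\theta^0$ is a commutator with a smooth
kernel:
\[
 h^0:=\cD\theta^0=i\chi e^{i\alpha}[\Omega,\mathsf P_+]f
 =-\frac{\chi e^{i\alpha}}{2\pi}\int\frac{\Omega(t,w)-\Omega(t,w')}{w-w'}\,f(t,w')\,dw' .
\]
Both $\theta^0$ and $h^0$ have mean zero. Put $n(t)=\|f(t,\cdot)\|_{H^{r-2}(\R)}$. As $r-2>-1$ and
$\|\Omega\|_{C^4}\le CB^p$, we get $\|h^0\|_2\le CB^pn$.

Next we estimate the action $U\theta^0\cdot\nabla q=XA\theta^0$ of the wave on the fluid. By duality
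and interpolation, the map $g\mapsto\chi e^{i\alpha}g(w)$ from $H^{r-2}(\R)$ to $H^{r-2}(K)$ has norm
at most $CB^p$. Moreover $X\theta^0=ia\theta^0$, so $X$ costs no derivative. The commutator
$[\Delta,X]$ has order two. Therefore
\[
 \|XA\theta^0\|_r\le\|X\theta^0\|_{r-2}+\|[\Delta,X]A\theta^0\|_{r-2}\le CB^pn .
\]
Varying $\xi$ translates the Fourier transform of $f$. Since $r<3/2$,
\begin{equation}\label{eq:orr}
 \av n(t)^2\le\frac CN\int_\R(1+k^2)^{r-2}\,dk\le\frac CN .
\end{equation}
We conclude that
\begin{equation}\label{eq:cost}
 \av\int_0^{t_1\wedge\tau}\big(\|h^0\|_r^2+\|U\theta^0\cdot\nabla q\|_r^2\big)dt
 \le\frac CN\int_0^\tau B^p\,dt\le C .
\end{equation}

\emph{Step 2: the exact wave.} Let $\theta$ solve
\[
 \partial_t\theta+V\cdot\nabla\theta+\nu L\theta=h^0,\qquad\theta_0=0 .
\]
The error $e=\theta-\theta^0$ solves the same equation with the source
$-\nu L\theta^0-(R\partial_w+S\partial_\alpha)\theta^0$. By \eqref{eq:theta0}, the norm of this source in
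$L^1_tL^2_x$ is at most $C\eps_1$, where
\[
 \eps_1=\nu M^{2m}N^{1+\gamma}=N^{-1+\rho/2+\gamma}.
\]
The energy estimate gives $\sup\|e\|^2+\nu\int\|e\|_m^2\le C\eps_1^2$. This proves (b). Put
$v=1+\|e\|_m/(\eps_1N^m)$. Then $\int v^2\le CN$, and $\|e\|_s\le C\eps_1N^sv^{s/m}$ for
$0\le s\le m$. Hence
\begin{equation}\label{eq:cost2}
 \int\|Ue\cdot\nabla q\|_r^2\,dt\le C\int B^2\|e\|_{r-1}^2\,dt\le C\eps_1^2N^{2r-1}
 =CN^{2\gamma-\rho}.
\end{equation}

\emph{Step 3: the shift.} With $\theta_\R=\re\theta$, property (a) holds for
\[
 h=\re h^0+U\theta_\R\cdot\nabla q
 +\big(U\theta_\R\cdot\nabla z+Uz\cdot\nabla\theta_\R+\sigma\sqrt\nu\,U\theta_\R\cdot\nabla\theta_\R\big).
\]
The first two terms are controlled by \eqref{eq:cost} and \eqref{eq:cost2}. We have
$\|\theta\|_3\le CN^4v^{1/2}$. So by \eqref{eq:q1} the bracket has $H^2$-norm at most
$C\eps_0N^4(bv)^{1/2}+C\sqrt\nu N^8v$. The time integral of its square is $o(1)$. This proves (c).
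\end{proof}

\subsection*{Proof of the main theorems}
\addcontentsline{toc}{subsection}{Proof of the main theorems}

We use a standard consequence of Girsanov's theorem. If $h$ is adapted, the relative entropy
of the law of $W+\int_0^\cdot h\,dt$ with respect to the law of $W$ is at most
$\frac12\EE\int\|Q^{-1/2}h\|^2dt$. See \cite[Proposition 1]{Le} or \cite[Appendix A]{BKS}; the
Hilbert space case follows by finite-dimensional projection. By (Q),
$\|Q^{-1/2}h\|\le C\|h\|_r$.

\begin{proof}[Proof of the first main theorem]
We continue to assume \ref{setup:contra}. Extend $h$ by zero and put
$\hat W=W+\sigma\int_0^\cdot h\,dt$. Apply the entropy bound conditionally on $(\omega_0,y,\xi)$. By
Pinsker's inequality, the laws of $(\omega_0,y,\xi,W)$ and $(\omega_0,y,\xi,\hat W)$ are within
$C\sigma$ in total variation. Fix $\sigma$, independently of $N$, so that $C\sigma\le0.01$.

All our constructions are measurable functions of $(\omega_0,y,\xi,W)$. A hat marks the same
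functions evaluated at $\hat W$. By uniqueness, $\hat\omega=\omega+\sigma\sqrt\nu\re\theta$ up to time
$t_1\wedge\tau$. Lemma \ref{lem:good} and Propositions \ref{prop:nowave} and \ref{prop:shift} show
that, with probability at least $0.9$, both $\cG^*$ and $\hat\cG^*$ occur, $\int\|h\|_r^2\le N$, and
\begin{equation}\label{eq:both}
 |\lan\omega_{t_1},\zeta_{t_1}\ran|+|\lan\hat\omega_{\hat t_1},\hat\zeta_{\hat t_1}\ran|=o(\sqrt\nu).
\end{equation}
We show that this event is empty.

For $t\le t_1$ we have $\hat q-q=\sigma\sqrt\nu\,P(\re\theta-\int_0^th)$, so
$\|\hat q-q\|_{C^{10}}\le\sqrt\nu N^2$. By Proposition \ref{prop:band}, the band over $I_{3/2}$
persists along the segment from $q_t$ to $\hat q_t$. It ends at the corresponding part of
$\hat\cA_t$, by continuity in $t$. Apply Lemmas \ref{lem:chart} and \ref{lem:moving} to this
segment, with velocity zero. They show that $\hat\alpha-\alpha$ is constant up to
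$O(\sqrt\nu N^3)$, and that $\hat a-a=O(\sqrt\nu N^3)$. By \eqref{eq:T}, the twists then differ by
$O(\sqrt\nu N^4)$. So $\|\hat\phi-\phi\|_{C^1}\le C\sqrt\nu N^5$.

The definition of $\cG^*$ now gives $\hat t_1=t_1$. At this time,
$\|\hat\zeta-e^{is}\zeta\|\le\sqrt\nu N^6$ for some $s\in\R$. Moreover
$\|P_D^\perp\hat\omega\|\le CD^{-m}N^{1/2}$, because $t_1$ is an integer, and $P_D\zeta$ and $P_D\hat\zeta$
are $O(N^{-\infty})$. Hence, at time $t_1$,
\[
 |\lan\hat\omega,\hat\zeta\ran|=|\lan\hat\omega,\zeta\ran|+o(\sqrt\nu)
 \ge\sigma\sqrt\nu\,|\lan\re\zeta,\zeta\ran|-|\lan\omega,\zeta\ran|-o(\sqrt\nu).
\]
Since $\int\zeta^2=0$, we have $\lan\re\zeta,\zeta\ran=\frac12\|\zeta\|^2\ge c$. This contradicts
\eqref{eq:both}.
\end{proof}

\begin{proof}[Proof of the second main theorem]
It\^o's formula for $\|P_k\omega\|^2$, stationarity and \eqref{eq:balance} give
\[
 \Pi_\nu^Z(k)=\tfrac12\tr(P_kQ)-\int\lan LP_k\omega,\omega\ran\,d\mu_\nu
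 =\int\lan LP_k^\perp\omega,\omega\ran\,d\mu_\nu-\tfrac12\tr(P_k^\perp Q).
\]
The same identities hold for $\Pi^E_\nu$ with $AL$ and $AQ$ in place of $L$ and $Q$. Choose $k_*$
with $\tr(P_{k_*}^\perp Q)\le c_*$. The bounds on $\Pi_\nu^Z$ follow from the first main theorem.

By the exponential moment in \eqref{eq:balance}, the first expression for each flux passes to
the limit $\mu_0$ for fixed $k$. Letting $k\to\infty$ gives the two statements on enstrophy, with
$\eta_*\ge c_*$. Since $\int\lan LP_k^\perp\omega,A\omega\ran\,d\mu_\nu\le\eta_Z/k^2$, the energy balance
passes to the limit as well. Therefore
\[
 \Pi_0^E(k)=\int\lan LP_k^\perp\omega,A\omega\ran\,d\mu_0-\tfrac12\tr(P_k^\perp AQ).
\]
The last identity follows from $\int_0^\infty P_k^\perp\,2k\,dk=-\Delta$.
\end{proof}

\section{Limitations and possible extensions}\label{sec:ext}

We indicate where the hypotheses enter. None of the extensions below is proved here.

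\subsection*{Smoother noise}
\addcontentsline{toc}{subsection}{Smoother noise}
A packet at wavenumber $k$ acts on the fluid with strength $k^{-2}$, and cancelling this action
costs $k^{2r-4}$ per unit time. This is the origin of the condition $r<3/2$ in \eqref{eq:orr}. For
smoother noise, part of the action must be left in place, and its amplification by the flow has
to be controlled. For the averaged Euler equations considered in \cite{MMS} the strength is
$k^{-4}$, which suggests the range $r<7/2$.

\subsection*{Ordinary viscosity}
\addcontentsline{toc}{subsection}{Ordinary viscosity}
For $m=1$ the balance relation bounds the vorticity only in $H^1$. Corollary \ref{cor:support}
remains valid, but nothing guarantees a band of regular level curves. This case remains open.

\subsection*{The size of the flux}
\addcontentsline{toc}{subsection}{The size of the flux}
The constant $c_*$ comes from a compactness argument and is not explicit. On a fixed surface
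$\eta_*<\eta_Z$, since the limit measure still dissipates energy. A complete cascade, with
$\eta_*/\eta_Z\to1$, can only be expected when the forcing scale is small compared with the surface,
as in \cite{BCPW}.

\appendix

\section{Essentials on bands of level curves}\label{app}

\begin{setup}\label{setup:band}
Let $q$ be a sufficiently smooth function on $(K,g_K)$ and $I$ a compact interval with midpoint
$w_c$. A \emph{band} of $q$ over $I$ is a connected component $\cA$ of $q^{-1}(I)$ without critical
points. It is an annulus fibred over $I$ by closed level curves. Put
\[
 X=\nabla^\perp q,\qquad Y=\nabla q/|\nabla q|^2,\qquad Y^*=Y+\Div Y .
\]
Let $T(w)$ be the period of $X$ on the curve $q=w$, and let $\overline F(w)$ be the time average of a
function $F$ over this orbit. The \emph{signed frequency} is $a=\pm2\pi/T$, with a sign that we
are free to fix. From $Yq=1$ and the divergence theorem,
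\begin{equation}\label{eq:comm}
 XY=Y^*X,\qquad(T\overline F)'=T\,\overline{Y^*F}.
\end{equation}
The \emph{angle} $\alpha\colon\cA\to\R/2\pi\mathbb Z$ is determined up to a constant by $X\alpha=a(q)$
and $\overline{Y\alpha}=0$. In the chart $(w,\alpha)=(q,\alpha)$ we have $X=a\partial_\alpha$. The area element
is $|a|^{-1}dw\,d\alpha$, and $\overline F$ is the mean over $\alpha$.
\end{setup}

\begin{lem}\label{lem:twist}
Under \textup{(K)}, every eigenfunction $q\in H\setminus\{0\}$ has a band on which $T'$ does not
vanish.
\end{lem}

\begin{proof}
Take a regular closed level curve and the maximal family $\Gamma_w$, $w_-<w<w_+$, of regular
closed level curves that continues it. Suppose that $T$ is constant. By maximality,
$\min_{\Gamma_w}|\nabla q|\to0$ along sequences $w\to w_\pm$. Gronwall's inequality along $X$ gives
$\max_{\Gamma_w}|\nabla q|\le e^{CT}\min_{\Gamma_w}|\nabla q|$. So the lengths of these curves tend to
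zero, and they bound discs of vanishing area. Once the discs are small, the annulus between
the curves lies outside them. The annulus and the two discs then form a closed surface, which
must be $K$. Thus $K$ is a sphere and the family has full area. As the area element is
$T\,dw\,d\alpha/2\pi$, the function $q$ is uniformly distributed, contrary to (K).
\end{proof}

\begin{rem}\label{rem:generic}
Condition (K) holds for a residual set of smooth metrics on the sphere. Indeed, a uniformly
distributed $q\in H$ has $\max q=-\min q$. The metrics whose $j$th eigenvalue $\lambda$ is simple form
an open dense set \cite{Uh}. In it, the condition $\max q\ne-\min q$ on the eigenfunction is open.
If the condition fails, add to $q$ a small positive bump at a maximum point and call the result
$\tilde q$. Then $\tilde q$ is an eigenfunction of the nearby metric
$(-\Delta\tilde q/\lambda\tilde q)\,g_K$. So the condition is dense as well.
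\end{rem}

\begin{lem}\label{lem:chart}
Let $C^{-1}\le T\le C$ and $J\ge1$. Suppose that $|\nabla q|\ge1/J$ on $\cA$ and that
$\|q\|_{C^i}\le C_iJ^i$ for $1\le i\le j+3$. Then $a$, $1/a$, the chart $(q,\alpha)$ and its inverse
have derivatives up to order $j$ bounded by $C_jJ^{pj}$.
\end{lem}

\begin{proof}
By \eqref{eq:comm}, for $n\ge1$,
\[
 T^{(n)}=T\,\overline{(Y^*)^n1},\qquad XY^n\alpha=(Y^*)^na(q),\qquad
 \overline{(Y^*)^{n-1}Y\alpha}=0 .
\]
The first identity bounds the derivatives of $a$ and $1/a$. The second bounds $X^lY^n\alpha$ for
$l\ge1$, and hence the oscillation of $Y^n\alpha$ on each level curve. The third expresses the mean of
$Y^n\alpha$ through the functions $Y^i\alpha$ with $i<n$. In this induction each derivative costs a
fixed power of $J$. So does the passage from the frame $X,Y$ to a fixed frame. The Jacobian of
the chart has modulus $|a|$, so the inverse obeys bounds of the same form.
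\end{proof}

For a divergence-free vector field $V$, define the \emph{twist}
\begin{equation}\label{eq:T}
 \cT[q,V]=a\,\overline{|\nabla q|^{-2}(\mathcal L_Vg_K)(X,Y)} .
\end{equation}

\begin{lem}\label{lem:moving}
Let $q_t$ be a $C^1$ path of smooth functions with a continuous family of bands over $I$. Let $V_t$
be a continuous path of smooth divergence-free fields. Put $R=\partial_tq+V\cdot\nabla q$ and
$\Omega(t,w)=\int_{w_c}^w\cT[q_t,V_t]$. Then
\begin{equation}\label{eq:adot}
 \partial_ta=a\,\overline{\Div(RY)} .
\end{equation}
The constants in the angles can be chosen, depending only on the past, so that
\eqref{eq:material} holds. Here $S$ is obtained from $R$ and $\nabla R$ by a fixed number of linear
operations. These are integrations in $\alpha$ or $w$, and multiplications by polynomials in
$|\nabla q|^{-2}$ and in the derivatives of the chart up to order two. Moreover $\cT[q,X]=a'$.
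\end{lem}

\begin{proof}
The field $\tilde\cD=\partial_t+\tilde V\cdot\nabla$ with $\tilde V=V-RY$ annihilates $q$. So
$\tilde\cD=\partial_t|_{w,\alpha}+\tilde\Omega\partial_\alpha$ with $\tilde\Omega=\tilde\cD\alpha$. Differentiating the
relations that define $X$ and $Y$, we find
\[
 [\tilde\cD,X]=\Div(RY)\,X,\qquad
 [\tilde\cD,Y]=-|\nabla q|^{-2}(\mathcal L_{\tilde V}g_K)(X,Y)\,X .
\]
Apply the first identity to $\alpha$. This gives $X\tilde\Omega=\partial_ta-a\Div(RY)$. Averaging proves
\eqref{eq:adot}, and then $\partial_\alpha\tilde\Omega=\overline{\Div(RY)}-\Div(RY)$. Apply the second
identity to $\alpha$ and average, using $Y=\partial_w+(Y\alpha)\partial_\alpha$ and $\overline{Y\alpha}=0$. This gives
\[
 \partial_w\overline{\tilde\Omega}=\cT[q,V]-a\,\overline{|\nabla q|^{-2}(\mathcal L_{RY}g_K)(X,Y)}
 -2\,\overline{(Y\alpha)\,\partial_\alpha\tilde\Omega}.
\]
Choose the constant in $\alpha$ so that $\overline{\tilde\Omega}(t,w_c)=0$. Then
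$S=\tilde\Omega-\Omega+R\,Y\alpha$ has the stated form. If $q$ is independent of time and $V=X$, then $R=0$
and $\tilde\Omega=a(w)-a(w_c)$. This gives the last claim.
\end{proof}

\begin{lem}\label{lem:grad}
Let $B\ge1+\|q\|_{C^3}$, and let $\eps=|\nabla q(x_0)|>0$ be small depending only on $K$. Let $O$ be the
disc of radius $2\eps^{1/2}$ about $x_0$. Then $|q-q(x_0)|\le CB\eps$ on $O$. Moreover, $O$ contains
either a critical point of $q$, or a set of area at least $c\,\eps^{5/4}$ on which
$|q-q(x_0)|\le CB\eps^{3/2}$.
\end{lem}

\begin{proof}
The first claim is Taylor's formula. Work in normal coordinates at $x_0$, and let $\mathsf H$ be the
Hessian of $q$ there. Suppose that both eigenvalues of $\mathsf H$ have modulus at least
$C_1B\eps^{1/2}$, with $C_1$ large. Then $x\mapsto x-\mathsf H^{-1}\partial q(x)$ is a contraction of the
disc of radius $\eps^{1/2}$, and its fixed point is critical. Otherwise, take the rectangle centred at
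$x_0$ with side $\eps^{1/2}$ along an eigenvector with small eigenvalue and side $\eps^{3/4}$ across it.
On this rectangle every term of Taylor's formula is at most $CB\eps^{3/2}$.
\end{proof}

\end{document}
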